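\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\dd}{i\partial\bar\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Long-time existence and convergence of the regularised Calabi flow and the pseudo-Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Calabi flow can become singular in finite time, even in a class which contains a metric of constant scalar curvature. We show that an arbitrarily small regularisation removes this defect. On any compact K\"ahler manifold and for any $\varepsilon>0$, the flow $(1-\varepsilon\Delta)\partial_tu=S-\bar S$ exists for all time from every initial metric, and converges exponentially to a constant scalar curvature metric whenever the class contains one. As $\varepsilon\to0$ it tends to Calabi flow, on any compact interval where the latter is smooth. Existence and convergence also hold at the other end of the family, $\varepsilon=\infty$, which is the pseudo-Calabi flow. This proves Chen's conjecture on that flow in all dimensions, and gives a flow proof of the Chen--Cheng existence theorem.
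\end{abstract}

\section{Introduction}

\subsection{Overview of results}

A metric of constant scalar curvature (a cscK metric) is the preferred representative of its K\"ahler class, and one would like a canonical way of deforming any other metric in the class into it. Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$. Write $\omega_u=\omega+\dd u$, let $S$ be the scalar curvature of $\omega_u$ and let $\bar S$ be its average. Calabi \cite{calabi} proposed the flow
$$
\dot u=S-\bar S .
$$
Fine \cite{fine} showed that, in the polarised case, Calabi flow is the limit of finite-dimensional balancing flows for as long as it exists. The hope was that it always exists and that it finds a cscK metric if there is one. However, a recent preprint \cite{openai} constructs a metric on $\mathbb{CP}^{10}$ whose Calabi flow is singular in finite time.

We prove that Calabi's programme succeeds, in all dimensions, after an arbitrarily small change to the equation. Let $\Delta=\tr_{\omega_u}\dd$ be the Laplacian of the evolving metric. For $\varepsilon>0$, the \emph{regularised Calabi flow} is
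\begin{equation}\label{regularised}
(1-\varepsilon\Delta)\dot u=S-\bar S .
\end{equation}
After putting $a=1/\varepsilon$ and rescaling time, this becomes
\begin{equation}\label{flow}
(a-\Delta)\dot u=S-\bar S,\qquad \int_X\dot u\,\omega_u^n=0 .
\end{equation}
Equation \eqref{flow} also makes sense for $a=0$, where it is the \emph{pseudo-Calabi flow} of Chen--Zheng \cite{chen-zheng}.

\begin{theorem}\label{existence}
For every $a\geq0$ and every smooth initial K\"ahler metric on $X$, the flow \eqref{flow} has a unique smooth solution for all $t\geq 0$.
\end{theorem}

\begin{theorem}\label{convergence}
Suppose that $[\omega]$ contains a cscK metric, or that the K-energy is proper modulo $\Aut_0(X)$. Then, for every $a\geq0$ and every initial metric in $[\omega]$, the solution of \eqref{flow} converges to a cscK metric, exponentially fast in every $C^r$-norm.
\end{theorem}

The class need not be rational and $X$ may have holomorphic vector fields. It is the flow itself which converges, without correction by automorphisms. The case $a=0$ of these theorems settles Chen's long-time existence conjecture and convergence question for the pseudo-Calabi flow \cite[Conjecture 8.3 and Question 8.5]{chen-zheng}. Our last result is the counterpart for \eqref{regularised} of Fine's approximation theorem.

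\begin{theorem}\label{limit}
Suppose that a Calabi flow $u^0$ is smooth on $[0,T]$, and let $u^\varepsilon$ solve \eqref{regularised} with the same initial value. Then $\|u^\varepsilon(t)-u^0(t)\|_{C^r}\leq C_r\varepsilon$ for all $r$, all $t\in[0,T]$ and all sufficiently small $\varepsilon$.
\end{theorem}

We make no claim about the limit $\varepsilon\to0$ beyond a singular time of Calabi flow.

\subsection{A gradient flow interpretation}

Let $\HH$ be the space of smooth K\"ahler potentials and put $V=\int\omega^n$. The K-energy $\M$ is defined by $\M(0)=0$ and $d\M(f)=-V^{-1}\int f(S-\bar S)\,\omega_u^n$. Calabi flow is its downward gradient flow for the $L^2$-metric on $\HH$. Equation \eqref{flow} is its downward gradient flow for the metric
$$
\|f\|_a^2=\frac1V\int_X\left(|\nabla f|^2+af^2\right)\omega_u^n ,
$$
and so along \eqref{flow} we have
\begin{equation}\label{dissipation}
\frac{d\M}{dt}=-\|\dot u\|_a^2 .
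\end{equation}

Let $I(\omega,\omega_u)=V^{-1}\int u\,(\omega^n-\omega_u^n)$ be Aubin's functional and put $G=\Aut_0(X)$. We say that $\M$ is \emph{proper modulo $G$} if it is bounded below and $\inf_{\sigma\in G}I(\omega,\sigma^*\omega_u)$ is bounded on each sublevel set of $\M$. Berman--Darvas--Lu \cite{bdl} proved that this holds whenever $[\omega]$ contains a cscK metric, and Chen--Cheng \cite{chen-cheng} proved the converse. We prove Theorem \ref{convergence} assuming only properness, so we obtain a new proof of that converse.

\subsection{Additional context}

Calabi flow on Riemann surfaces exists for all time and converges, by work of Chru\'sciel \cite{chrusciel}. In general, Chen--He \cite{chen-he-flow} proved short-time existence and stability near cscK metrics, and Streets \cite{streets} constructed global weak solutions in a metric completion of $\HH$. On complex surfaces, Li--Wang--Zheng \cite{lwz-surfaces} have shown that the flow continues while the Sobolev constant stays bounded.

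When $c_1(X)$ is a multiple of $[\omega]$, the pseudo-Calabi flow is the normalised K\"ahler--Ricci flow. A variant adapted to extremal metrics was introduced by Simanca \cite{simanca}. For arbitrary classes, Chen--Zheng \cite{chen-zheng} proved short-time existence, continuation under a Ricci bound and stability near cscK metrics. Cheng--Tian \cite{cheng-tian} extended the stability theorem to initial metrics whose volume form is uniformly close to that of a cscK metric. The work closest to ours is that of Tian--Zheng \cite{tian-zheng}, who proved the case $a=0$ of Theorems \ref{existence} and \ref{convergence} for torus-invariant metrics on toric manifolds. Their argument relies on the convexity of toric potentials.

\subsection{Overview of proofs}

\subsubsection{The coupled system}

Put $\chi=\Ric(\omega)$. Scaling $\omega$ only rescales $a$ and $t$, so we assume throughout that $-\omega\leq\chi\leq\omega$. We write $\tr_u$ for the trace with respect to $\omega_u$ and normalise gradients by $\Delta f^2=2f\Delta f+2|\nabla f|^2$. Set
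$$
F=\log\frac{\omega_u^n}{\omega^n},\qquad P=\dot u-F .
$$
Since $S=\tr_u\chi-\Delta F$ and $\dot F=\Delta\dot u$, the flow \eqref{flow} satisfies
\begin{equation}\label{system}
\dot u=F+P,\qquad (\partial_t-\Delta)F=\Delta P=a\dot u+\bar S-\tr_u\chi .
\end{equation}
It is a parabolic Monge--Amp\`ere equation with a non-local term $P$.

\subsubsection{A resolvent estimate}

Cheng--Tian \cite{cheng-tian} showed that, when $a=0$, higher order estimates follow from a bound on $F$ and a modulus of continuity for $P$. The difficulty is that a bound on $F$ does not make $\Delta$ uniformly elliptic, so the usual theory gives no such modulus. We use the following estimate instead.

\begin{theorem}\label{kato}
Let $u\in\HH$ satisfy $|F|\leq K$, and let $h$ be a smooth function with $|h|\leq K$ and $|\Delta h|\leq K\tr_u\omega$. Put $q=\tr_u\omega+|\nabla h|^2$. There are $\alpha,C>0$, depending only on $(X,\omega)$ and $K$, such that $(k-\Delta)^{-1}q\leq Ck^{-\alpha}$ for all $k\geq1$. Consequently, for every smooth $f$,
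\begin{equation}\label{form}
\int_Xqf^2\,\omega_u^n\leq Ck^{-\alpha}\int_X\left(|\nabla f|^2+kf^2\right)\omega_u^n .
\end{equation}
\end{theorem}

This does the job which the theory of Caffarelli--Guti\'errez \cite{caffarelli-gutierrez} does for the linearised real Monge--Amp\`ere equation. (If $F$ is H\"older continuous, much more follows from the global Schauder estimate of Li--Wang--Zheng \cite{lwz-schauder}. Along the flow we know only that $F$ is bounded.)

To prove Theorem \ref{kato} we approximate $u$ to within $O(1/k)$ by the solution of an Aubin--Yau equation. Following Berman \cite{berman} and Darvas--Zhang \cite{darvas-zhang}, one can think of this as a transcendental version of the $k^{\mathrm{th}}$ projective approximation. Its merit for us is a lower bound on Ricci curvature. We construct plurisubharmonic peak functions for all metrics with such a bound. They replace the peak sections of Donaldson--Sun \cite{donaldson-sun} and Liu--Sz\'ekelyhidi \cite{liu-szekelyhidi}, and need neither a polarisation nor a lower bound on the volume of balls.

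\subsubsection{Outline of arguments}

In \S\ref{volume} we bound $F$ from above in terms of the entropy. The peak functions are built in \S\ref{peaks} and used in \S\ref{resolvent} to prove Theorem \ref{kato}. In \S\ref{higher} we show that an upper bound on $F$ controls all derivatives of the flow, which gives Theorem \ref{existence}. Theorem \ref{convergence} is proved in \S\ref{completing} and Theorem \ref{limit} in \S\ref{calabi limit}.

We use freely the theorems of Aubin and Yau \cite{yau}. For a K\"ahler form $\theta$, a smooth function $f$ and $N\geq0$, they solve $(\theta+\dd\psi)^n=e^{N\psi+f}\theta^n$ with $\theta+\dd\psi>0$, provided that the total volumes agree when $N=0$.

\section{Controlling the volume form}\label{volume}

In this section constants depend on $(X,\omega)$ and $a$. The Monge--Amp\`ere energy $E$, defined by $E(0)=0$ and $dE(f)=V^{-1}\int f\omega_u^n$, satisfies $\inf u\leq E(u)\leq\sup u$ and is constant along \eqref{flow}. We always normalise the flow by $E(u)=0$, so that $|u|\leq\osc u$. The entropy is $\Ent(u)=V^{-1}\int F\omega_u^n\geq0$. Since $Fe^F\geq-1$, for every $L>0$ we have
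\begin{equation}\label{chebyshev}
\int_{\{F\geq L\}}\omega_u^n\leq \frac{\Ent(u)+1}{L}\,V .
\end{equation}

\subsection{The entropy}

\begin{lemma}\label{entropy}
Along a smooth solution of \eqref{flow} on $[0,T)$,
$$
I(t)\leq C\big(1+I(0)+t(\M(0)-\M(t))\big),\qquad \Ent(t)\leq\M(0)+C(1+I(t)),
$$
where the arguments denote time. If $T$ is finite, the entropy is bounded.
\end{lemma}

\begin{proof}
Let $D=I-J$ be the difference of Aubin's functionals. We use the standard facts \cite{tian-book} that
$$
\frac{I}{n+1}\leq D\leq I,\qquad \frac1V\int|\nabla u|^2\omega_u^n\leq nI,\qquad \dot D=\frac1V\int\langle\nabla u,\nabla\dot u\rangle\,\omega_u^n,
$$
and that $|\M-\Ent|\leq C(1+I)$, by the Chen--Tian formula for $\M$. They give $\dot D\leq C\sqrt{1+D}\,\|\dot u\|_a$. Together with \eqref{dissipation} and Cauchy--Schwarz this proves the two inequalities. Now choose $B$ so large that $\Phi=\M+B(1+D)\geq \Ent+1+D$. Then
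$$
\dot\Phi\leq-\|\dot u\|_a^2+BC\sqrt{1+D}\,\|\dot u\|_a\leq C'\Phi ,
$$
so $\Phi$ is bounded on finite intervals.
\end{proof}

\subsection{Two elliptic estimates}

By the H\"ormander--Tian estimate \cite{tian-book}, there is $\alpha_0>0$ such that $\int e^{-2\alpha_0\psi}\omega^n\leq C$ for all $\psi\in\HH$ with $\sup\psi=0$. Ko\l odziej \cite{kolodziej} proved that an $L^2$-bound on the Monge--Amp\`ere density bounds the oscillation of the potential. So to each such $\psi$ we can associate $\hat\psi\in\HH$ with
\begin{equation}\label{hat}
|\hat\psi|\leq C,\qquad \omega_{\hat\psi}^n\geq C^{-1}e^{-\alpha_0\psi}\omega^n .
\end{equation}

\begin{lemma}\label{sublinear}
For each $\eta>0$ there is $C_\eta$ such that, if $u,\psi\in\HH$ and $\omega_\psi^n\leq2\omega_u^n$, then
$$
\osc\psi\leq\eta\sup F+C_\eta(1+\Ent(u)).
$$
\end{lemma}

\begin{proof}
Suppose first that $\xi\in\HH$ has $\sup\xi=0$ and $\omega_\xi^n\leq e^m\omega^n$. At a minimum of $\xi-\hat\xi$ we have $e^{-\alpha_0\xi}\leq Ce^m$. Hence $\osc\xi\leq C(1+m)$.

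Now let $\sup\psi=0$, $\eta\leq1/2$, $H=\Ent(u)$ and $L=2(H+2)\eta^{-n}$. Choose a smooth $f$ with $1_{\{F\geq L+1\}}\leq f\leq1_{\{F\geq L\}}$ and solve
$$
\omega_\xi^n=c\,(\omega^n+Lf\omega_u^n),\qquad\sup\xi=0 .
$$
By \eqref{chebyshev}, $(H+2)^{-1}\leq c\leq1$, and by the first paragraph $\osc\xi\leq C(L+\sup F)$. At a minimum of $\psi-\eta\xi-\frac12\hat\psi$ we have $\omega_\psi\geq\eta\omega_\xi+\frac12\omega_{\hat\psi}$, so
$$
2\omega_u^n\geq\omega_\psi^n\geq2f\omega_u^n+C^{-1}e^{-\alpha_0\psi}\omega^n .
$$
As $(1-f)e^F\leq e^{L+1}$, it follows that $\psi\geq-CL$ at this point. Therefore $\psi\geq-CL-C\eta\sup F$ everywhere. The constant $C$ is independent of $\eta$, so this proves the lemma.
\end{proof}

The next argument is in the spirit of the Green's function estimates of Guo--Phong--Sturm \cite{gps} and Guedj--T\^o \cite{guedj-to}.

\begin{lemma}\label{median}
If $a=0$ then $|P|\leq\eta\sup F+C_\eta(1+\Ent(u))$ for each $\eta>0$.
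\end{lemma}

\begin{proof}
Let $m$ be a median of $P$ for the measure $\omega_u^n$, and choose a smooth $f$ with $1_{\{P\geq m+1\}}\leq f\leq1_{\{P>m\}}$. Solve $\omega_\psi^n=(f+c)\omega_u^n$, where necessarily $\frac12\leq c\leq1$. On $\{P\geq m+1\}$ the arithmetic--geometric mean inequality gives $\Delta(\psi-u)\geq n(3/2)^{1/n}-n>0$. Also $\Delta(\pm P-u)\geq-C$ by \eqref{system}. So for a suitable constant $B$, the function $P-u+B(\psi-u)$ has no maximum in $\{P\geq m+1\}$. Hence
$$
\sup P\leq m+1+C(\osc u+\osc\psi).
$$
The same argument applies to $-P$. We conclude by Lemma \ref{sublinear}, since the mean of $P$ is $-\Ent(u)$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{upper}
There is $\delta>0$ with the following property. Let $K\geq1/\delta$ and $T\leq K$, and let $u$ solve \eqref{flow} on $[0,T]$ with $F(\cdot,0)\leq K$ and $\Ent(u)\leq\delta K$ throughout. Then $F(\cdot,t)\leq\frac43K-t$ for $t\in[0,T]$.
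\end{proposition}

\begin{proof}
Let $K_*$ be the larger of $K$ and $\sup_{X\times[0,T]}F$. We will choose first $\eta\in(0,1)$ and then $\delta$; the constants $C$ depend on neither. If $\delta$ is small enough, Lemmas \ref{sublinear} and \ref{median} give $|u|\leq\eta K_*$, and also $|P|\leq\eta K_*$ when $a=0$.

Choose a smooth $f$ on $X\times[0,T]$ with $1_{\{F\geq\eta K_*\}}\leq f\leq1_{\{F\geq\eta K_*/2\}}$, and put $L=\eta/(4\delta)$. By \eqref{chebyshev}, $L\int f\omega_u^n\leq V$. Following Chen--Cheng \cite{chen-cheng-parabolic}, we introduce the auxiliary flow
\begin{equation}\label{auxiliary}
(-\dot\rho)\,\omega_\rho^n=\omega^n+Lf\omega_u^n,\qquad\rho(0)=0 .
\end{equation}
This has a smooth solution on $[0,T]$. Indeed, after taking logarithms it is a concave parabolic equation with linearisation $\mathcal L=\tr_\rho\dd+\dot\rho^{-1}\partial_t$. Differentiating it in $t$ bounds $\log(-\dot\rho)$, by the maximum principle. Next, $\mathcal L\log\tr_\omega\omega_\rho$ is bounded below by a multiple of $-\tr_\rho\omega$, whilst $\mathcal L\rho=n+1-\tr_\rho\omega$. This gives the Laplacian bound, and the Evans--Krylov theorem applies.

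We claim that $-CK_*\leq\rho\leq0$. The function $\rho$ decreases in $t$, and $E(\rho(T))\geq-2T$, so $\sup\rho(T)\geq-2K_*$. Put $\psi=\rho(T)-\sup\rho(T)$ and consider a minimum point $(x,t)$ of $\rho-\hat\psi+t$ on $X\times[0,T]$. If $t=0$ the claim follows. Otherwise $-\dot\rho\geq1$ and $\omega_\rho\geq\omega_{\hat\psi}$ there. The right-hand side of \eqref{auxiliary} is at most $e^{2K_*}\omega^n$, so \eqref{hat} gives $\psi(x)\geq-CK_*$. Thus $\rho(x,t)\geq\rho(x,T)\geq-CK_*$, and the claim follows again.

Put $A=a+2$ and $Q=F-Au+\eta\rho+t$. By \eqref{system} and the arithmetic--geometric mean inequality,
\begin{equation}\label{Q}
(\partial_t-\Delta)Q\leq C-2\dot u-\eta(\tr_u\omega_\rho-\dot\rho)\leq C-2\dot u-\eta(Lf)^{1/(n+1)} .
\end{equation}
Suppose that $Q$ attains its maximum at a point $(x,t)$ with $t>0$ and $F\geq\eta K_*$. We check that $\dot u(x,t)\geq-C$. If $a=0$ then $\dot u=F+P\geq0$ there. If $a>0$, the function $w=\dot u-Q$ satisfies $\Delta w\leq a\dot u+C$, by \eqref{system}. At a minimum point $y$ of $w(\cdot,t)$ we therefore have $\dot u(y)\geq-C/a$, and
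$$
\dot u(x)=w(x)+Q(x)\geq w(y)+Q(y)=\dot u(y).
$$
In both cases \eqref{Q} gives $\eta L^{1/(n+1)}\leq C$, which is false once $\delta$ is small.

So at the maximum either $t=0$ or $F<\eta K_*$. In either case $Q\leq K+(A+1)\eta K_*$, and hence $F\leq K-t+C\eta K_*$ everywhere. We choose $\eta$ with $C\eta\leq1/4$. Then $K_*\leq\frac43K$, and the result follows.
\end{proof}

\section{Peak functions}\label{peaks}

In this section and in \S\ref{unit scale}, $\theta$ is any K\"ahler form on $X$ with
$$
\Ric(\theta)\geq-\theta .
$$
Constants depend only on $n$ and on the parameters named in each statement. We use the Riemannian metric whose Laplace--Beltrami operator is $\Delta_\theta=\tr_\theta\dd$. Distances $d$, balls $B(x,R)$, volumes and unlabelled integrals refer to $\theta$. We write $V_x=\vol B(x,1)$ and $\theta_\psi=\theta+\dd\psi$.

We need some standard consequences of a lower Ricci bound; see \cite{li-book,saloff-coste,bgl}. The Bishop--Gromov theorem shows that $\vol B(x,R)$ is comparable to $V_x$ for each fixed $R$. Buser's Poincar\'e inequality says that
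\begin{equation}\label{buser}
\int_{B}|f-f_B|\leq C_R\int_B|\nabla f|_\theta,\qquad B=B(x,R),
\end{equation}
where $f_B$ is the mean of $f$. If $f$ is harmonic on $B$, the Cheng--Yau gradient estimate and the mean value inequality give
\begin{equation}\label{cheng-yau}
|\nabla f|_\theta(x)\leq C_RV_x^{-1}\int_B|f-f_B| .
\end{equation}
Finally, the heat kernel $H_t$ satisfies
\begin{gather}
H_s(x,y)\leq C_tV_x^{-1}\quad(s\geq t),\qquad \int d(x,\cdot)H_t(x,\cdot)\leq C(\sqrt t+t),\label{heat1}\\
\|\nabla H_tf\|_\infty\leq C(1+t^{-1/2})\|f\|_\infty,\qquad\int|\nabla H_t(x,\cdot)|\leq C(1+t^{-1/2}).\label{heat2}
\end{gather}
These come, in order, from the Li--Yau upper bound, Laplacian comparison, the reverse Poincar\'e inequality for the heat semigroup, and the Li--Yau gradient estimate integrated against $H_t$.

\subsection{Regularising potentials}

Let $\theta_\psi$ be K\"ahler and let $N\geq1$. The \emph{$N$-regularisation} of $\psi$ is the solution $\psi'$ of
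$$
\theta_{\psi'}^n=e^{N\psi'-(N-1)\psi}\,\theta^n .
$$

\begin{lemma}\label{regularisation}
We have $\Ric(\theta_{\psi'})\geq-N\theta_{\psi'}$. If $|\psi|\leq K$ and $|\log(\theta_\psi^n/\theta^n)|\leq K$, then $|\psi'-\psi|\leq2K/N$ and $|\log(\theta_{\psi'}^n/\theta^n)|\leq3K$.
\end{lemma}

\begin{proof}
The equation gives $\Ric(\theta_{\psi'})=\Ric(\theta)+\theta+(N-1)\theta_\psi-N\theta_{\psi'}$. The other claims follow from the maximum principle applied to $\psi'-\psi$.
\end{proof}

The next lemma says that regularisation is linear to first order. The important point is that the error involves no derivatives of $\psi$.

\begin{lemma}\label{quadratic}
For $N=2$ we have $\|\psi'-(2-\Delta_\theta)^{-1}\psi\|_\infty\leq C\|\psi\|_\infty^2$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$ let $p_s$ be the $2$-regularisation of $s\psi$, so that $p_0=0$ and $p_1=\psi'$. In this proof all operators and norms are those of $\theta_{p_s}$, whose Ricci curvature is bounded below by Lemma \ref{regularisation}. Differentiating the equation twice gives
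$$
h:=\partial_sp_s=(2-\Delta)^{-1}\psi,\qquad\partial_s^2p_s=-(2-\Delta)^{-1}|\dd h|^2 .
$$
Put $m=\|\psi\|_\infty$. By \eqref{heat2}, $|h|+|\nabla h|+|\Delta h|\leq Cm$. Bochner's formula gives
$$
|\nabla^2h|^2\leq\tfrac12\Delta|\nabla h|^2-\operatorname{div}(\Delta h\,\nabla h)+(\Delta h)^2+C|\nabla h|^2 .
$$
The operator $(2-\Delta)^{-1}\Delta$ is bounded on $L^\infty$, and so is $(2-\Delta)^{-1}\operatorname{div}$, by \eqref{heat2}. Hence $|\partial_s^2p_s|\leq Cm^2$, and the lemma follows from Taylor's formula.
\end{proof}

\subsection{Peaks and barriers}

\begin{lemma}\label{small peak}
There are $c_0,R_0>0$ such that for every $y\in X$ there is a smooth function $p_y$ with $\theta+\dd p_y>0$, $|p_y|\leq1$ and $p_y\leq p_y(y)-c_0$ outside $B(y,R_0)$.
\end{lemma}

\begin{proof}
Choose a smooth $f$ with $1_{B(y,1)}\leq f\leq1_{B(y,2)}$ and put $h=(1-\Delta_\theta)^{-1}f$. Then $0\leq h\leq1$ and $\int h=\int f\leq CV_y$. For small $\eta>0$, solve
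$$
\theta_\psi^n=e^{\psi-\eta f}\theta^n .
$$
Since $\Delta_\theta\psi\geq\log(\theta_\psi^n/\theta^n)=\psi-\eta f$, the maximum principle gives $0\leq\psi\leq\eta h$. So $\psi=\eta(h-r)$ with $0\leq r\leq1$. We have $\int(e^{\psi-\eta f}-1)=0$, and $e^s\leq1+s+s^2$ for $|s|\leq1$. Therefore
$$
\eta\int r=\int(\eta f-\psi)\leq\int(\psi-\eta f)^2\leq\eta^2\int(h+f)\leq C\eta^2V_y .
$$
By \eqref{heat1}, $(2-\Delta_\theta)^{-1}r(y)\leq t+C_t\eta$ for every $t>0$. This quantity therefore tends to zero with $\eta$, at a uniform rate.

Now consider
$$
h_2=(2-\Delta_\theta)^{-1}h=\int_0^\infty(e^{-t}-e^{-2t})H_tf\,dt .
$$
By the second estimate in \eqref{heat1}, there are $c,R_0>0$ such that $h_2(y)\geq c$ and $h_2\leq c/4$ outside $B(y,R_0)$. Let $p_y$ be the $2$-regularisation of $\psi$. By Lemma \ref{quadratic},
$$
p_y=\eta h_2-\eta(2-\Delta_\theta)^{-1}r+O(\eta^2).
$$
For a fixed small $\eta$ we get $p_y(y)\geq\frac34c\eta$, and $p_y\leq\frac12c\eta$ outside $B(y,R_0)$.
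\end{proof}

These peaks are low, but they can be patched together into one of unlimited height.

\begin{proposition}\label{barrier}
Let $g=\theta_\varphi$ be a K\"ahler form with $|\varphi|\leq K$, and let $x\in X$.
\begin{enumerate}
\item The heat kernel of $g$ satisfies $\int d(x,\cdot)H^g_t(x,\cdot)\,g^n\leq C(1+t)$.
\item There is $R_1=R_1(n,K)$ such that, if $\Delta_gW\geq W$ and $W\leq\kappa$ on $\overline{B}(x,R_1)$ for some $\kappa\geq0$, then $W(x)\leq\kappa/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Richberg's method of patching. Put $\sigma=c_0/(4R_0)$ and $\ell=-\sigma d(x,\cdot)$. On $B(y,2R_0)$ define $b_y=\ell(y)+p_y-p_y(y)$. Then $b_y(y)=\ell(y)$ and $b_y\leq\ell+C$, whilst $b_y\leq\ell-c_0/2$ outside $B(y,R_0)$. Choose finitely many points $y$ such that the open sets $\{b_y>\ell-c_0/4\}$ cover $X$. At each point, let $b$ be the largest of those $b_y$ which are defined there. No $b_y$ realises this maximum near the boundary of its domain. So $b$ is locally a maximum of finitely many smooth $\theta$-plurisubharmonic functions, and $|b-\ell|\leq C$.

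It follows that $\Delta_g(\varphi-b)\leq n$ in the weak sense. Dividing by $\sigma$ and adding a constant, we obtain a continuous function $\beta$ with
$$
\Delta_g\beta\leq n/\sigma\leq\beta,\qquad\beta\geq d(x,\cdot),\qquad\beta(x)\leq C .
$$
The first claim follows from $H^g_t\beta\leq\beta+nt/\sigma$. For the second, the maximum principle gives $W\leq\kappa\beta/R_1$ on $B(x,R_1)$.
\end{proof}

\begin{lemma}\label{comparison}
In Proposition \ref{barrier}, suppose also that $\Ric(g)\geq-Ng$ for some $N\geq1$ and that $|\log(g^n/\theta^n)|\leq K$. Then $H_1^g(x,\cdot)\leq CV_x^{-1}$.
\end{lemma}

\begin{proof}
Apply the first part of Proposition \ref{barrier} with $(\theta,g)$ replaced by $(Ng,N\theta)$. It shows that a $g$-ball of bounded radius about $x$ carries at least half of the heat kernel $H_1(x,\cdot)$ of $\theta$. By \eqref{heat1}, this ball has volume at least $V_x/C$. By Bishop--Gromov for $g$, so does the unit $g$-ball. Now apply \eqref{heat1} to $g$.
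\end{proof}

\section{Resolvent estimates}\label{resolvent}

\subsection{Estimates at unit scale}\label{unit scale}

We keep the notation of \S\ref{peaks} and fix a K\"ahler form $g=\theta_\varphi$ with
\begin{equation}\label{bounded}
|\varphi|\leq K,\qquad|\log(g^n/\theta^n)|\leq K .
\end{equation}
Constants may now depend on $K$. Nothing is assumed about the curvature of $g$. For $\lambda\in\{1,2,4\}$, define probability measures $\mu_x^\lambda$ by
$$
\int f\,d\mu_x^\lambda=\lambda(\lambda-\Delta_g)^{-1}f(x).
$$
We will show that they behave like the normalised volume measure on a $\theta$-ball about $x$.

\begin{lemma}\label{absolute continuity}
For each $\eta>0$ there are $R,\delta>0$ such that $\mu_x^\lambda(A)\geq1-\eta$ for every Borel set $A$ with $\vol(B(x,R)\setminus A)\leq\delta V_x$.
\end{lemma}

\begin{proof}
By Proposition \ref{barrier} we can fix $R$ with $\mu_x^\lambda(B(x,R))\geq1-\eta/2$. It remains to prove that $\mu_x^\lambda(Y)\leq\eta/2$ for compact $Y\subset B(x,R)$ with $\vol Y\leq\delta V_x$. Choose a smooth $f$ with $1_Y\leq f\leq1$ and $\int f\leq2\delta V_x$. For $L\geq1$, solve
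$$
\theta_\psi^n=e^{\psi+Lf}\theta^n .
$$
Then $-L\leq\psi\leq0$. Also $\int(1-e^\psi)=\int e^\psi(e^{Lf}-1)\leq e^L\int f$, so $\int|\psi|\leq C_L\delta V_x$.

Let $\psi'$ be the $2L$-regularisation of $\psi$ and let $H'_t$ be the heat kernel of $\theta_{\psi'}$. By Lemma \ref{regularisation}, $|\psi'-\psi|\leq1$ and Lemma \ref{comparison} applies to $\theta_{\psi'}$. The Laplacian of $\psi'$ in this metric is at most $n$. So on $B(x,R)$,
$$
\psi+1\geq\psi'\geq H_1'\psi'-n\geq-H_1'|\psi|-n-1\geq-C_{L,R}\,\delta-n-1 .
$$
If $\delta$ is small in terms of $L$ and $R$, we obtain $\psi\geq-n-3$ on $B(x,R)$. This bound is independent of $L$.

On $Y$ we now have $\tr_g\theta_\psi\geq n(\theta_\psi^n/g^n)^{1/n}\geq e^{L/n}/C$. On the other hand $\tr_g\theta_\psi=n+\Delta_g(\psi-\varphi)$, so
$$
\int\tr_g\theta_\psi\,d\mu_x^\lambda=n+\lambda\left(\int(\psi-\varphi)\,d\mu_x^\lambda-(\psi-\varphi)(x)\right)\leq C .
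$$
Thus $\mu_x^\lambda(Y)\leq Ce^{-L/n}$, with $C$ independent of $L$. We choose $L$ large and then $\delta$ small.
\end{proof}

We also need an inequality of Chern--Levine--Nirenberg type:
\begin{equation}\label{cln}
\int_{B(x,R)}(\tr_\theta g+\tr_g\theta)\leq C_RV_x .
\end{equation}
To prove it, let $\zeta$ be a Lipschitz function and put $\Theta=g^{j-1}\wedge\theta^{n-j}$. Multiply the identity $\dd e^\varphi=e^\varphi(g-\theta+i\partial\varphi\wedge\bar\partial\varphi)$ by $\zeta^2\Theta$, integrate by parts and use Cauchy--Schwarz. The result is
$$
\int\zeta^2e^\varphi g\wedge\Theta\leq\int\left(\zeta^2+|\nabla\zeta|_\theta^2\right)e^\varphi\,\theta\wedge\Theta .
$$
Take $\zeta$ to be a cut-off of the distance function. Induction on $j$ then gives $\int_{B(x,R)}g^j\wedge\theta^{n-j}\leq C_RV_x$, and \eqref{cln} follows.

\begin{lemma}\label{oscillation}
Given $R,\eta>0$ there are $R'$ and $C$ with the following property. For every smooth $f$ and every $x\in X$, there are a constant $c$ and a set $A\subset B(x,R')$ such that
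$$
\sup_A\,(f-c)^2\leq CV_x^{-1}\int_{B(x,R')}|\nabla f|_g^2
$$
and $\mu_y^\lambda(A)\geq1-\eta$ for all $y\in\overline B(x,R)$ and $\lambda\in\{1,2,4\}$.
\end{lemma}

\begin{proof}
We have $|\nabla f|_\theta^2\leq\tr_\theta g\,|\nabla f|_g^2$. So \eqref{buser} and \eqref{cln} give, for any radius $R'$ and $B=B(x,R')$,
\begin{equation}\label{poincare}
\left(V_x^{-1}\int_B|f-f_B|\right)^2\leq C_{R'}V_x^{-1}\int_B|\nabla f|_g^2 .
\end{equation}
Take $R'$ large and $c=f_B$, and apply Chebyshev's inequality and Lemma \ref{absolute continuity}.
\end{proof}

\begin{lemma}\label{harnack}
For every smooth $q\geq0$ and every $R>0$,
$$
V_x^{-1}\int_{B(x,R)}q\leq C_R\left((1-\Delta_g)^{-1}q-(2-\Delta_g)^{-1}q\right)(x).
$$
\end{lemma}

\begin{proof}
The difference on the right is $(1-\Delta_g)^{-1}(2-\Delta_g)^{-1}q$. So it suffices to show, for $\lambda=1,2$ and all $x$ and $R$, that the density of $\mu_x^\lambda$ is at least $1/(C_RV_x)$ on $B(x,R)$. Define $s$ by $e^{-\lambda s}=3/4$ and put
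$$
w=\lambda\int_s^\infty e^{-\lambda t}H_t^g(x,\cdot)\,dt .
$$
This is smooth and positive, $wg^n\leq\mu_x^\lambda$, $\int wg^n=3/4$ and $\Delta_gw\leq\lambda w$. Testing the last inequality against $\zeta^2/w$ gives
$$
\int\zeta^2|\nabla\log w|_g^2\,g^n\leq\int\left(2\lambda\zeta^2+4|\nabla\zeta|_g^2\right)g^n .
$$
By \eqref{cln} it follows that $\int_{B(x,R')}|\nabla\log w|^2_g\leq C_{R'}V_x$ for every $R'$. Apply Lemma \ref{oscillation} to $\log w$ with $\eta=1/4$. On the resulting set $A$ the oscillation of $\log w$ is bounded, and $\int_Awg^n\geq1/2$. Hence $w\geq1/(CV_x)$ on $A$. Finally $(2\lambda-\Delta_g)w\geq\lambda w$, so for $y\in B(x,R)$,
\[
w(y)\geq\frac12\int w\,d\mu_y^{2\lambda}\geq\frac38\inf_Aw .\qedhere
\]
\end{proof}

\subsection{Passing between scales}

We now prove Theorem \ref{kato}, by a version of Widman's hole-filling argument. Constants depend on $(X,\omega)$ and $K$. By Lemma \ref{sublinear} we may assume that $|u|\leq C$. Dividing $h$ by a constant, we may assume that $|h|\leq1$ and $|\Delta h|\leq\tr_u\omega$.

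For $k\geq1$, let $v$ be the $k$-regularisation of $u$ with respect to $\omega$, and put
$$
\theta=k\omega_v,\qquad g=k\omega_u,\qquad\varphi=k(u-v).
$$
By Lemma \ref{regularisation}, $\Ric(\theta)\geq-\theta$ and \eqref{bounded} holds with a constant independent of $k$. The Chern--Lu inequality gives $\Delta_{\omega_v}\log\tr_v\omega\geq-k-B\tr_v\omega$, with $B$ depending only on $\omega$. Applying the maximum principle to $\log\tr_v\omega-(B+1)v$, we find that $\tr_v\omega\leq Ck$. That is,
\begin{equation}\label{schwarz}
\omega\leq C\theta .
\end{equation}

\medskip
\noindent\emph{The trace term.} Put
$$
U_k=(k-\Delta)^{-1}\tr_u\omega=(1-\Delta_g)^{-1}\tr_g\omega,\qquad\kappa_k=\sup U_k .
$$
Then $U_{2k}=(2-\Delta_g)^{-1}\tr_g\omega$. Since $\tr_u\omega=n-\Delta u$, we have $\kappa_k\leq n+\osc u\leq C$. Fix $x$, and write $\mathcal B=\overline B(x,R_1)$ and $\mathcal E=(U_k-U_{2k})(x)$. We claim that
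\begin{equation}\label{hole1}
U_k(x)\leq C\mathcal E+\tfrac12\kappa_k .
\end{equation}
This is clear if $\mathcal E$ exceeds a fixed positive number, so we may suppose that $\mathcal E$ is small.

Fix a finite holomorphic atlas whose Euclidean metrics are comparable to $\omega$. By \eqref{schwarz} there is a uniform $r_0\in(0,1)$ such that each ball $B(y,r_0)$ lies in a chart. The real and imaginary parts of the coordinates are harmonic for $\theta$. Applying \eqref{cheng-yau} and \eqref{poincare} to them, and then Lemma \ref{harnack}, we obtain
$$
\tr_\theta\omega(y)\leq CV_y^{-1}\int_{B(y,r_0)}\tr_g\omega\leq C\mathcal E\qquad(y\in\mathcal B).
$$
So $\mathcal B$ has $\omega$-diameter at most $C\sqrt{\mathcal E}$, and it lies in a single chart, with coordinates $z$. A fixed multiple $\xi$ of $|z-z(x)|^2$ satisfies $\Delta_g\xi\geq\tr_g\omega$ and $0\leq\xi\leq C\mathcal E$ on $\mathcal B$. The function $W=U_k+\xi-\sup_{\mathcal B}\xi$ then has $\Delta_gW\geq W$ and $W\leq\kappa_k$ on $\mathcal B$. Proposition \ref{barrier} gives \eqref{hole1}.

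We may take $C\geq1$ in \eqref{hole1}. Rearranging gives $\kappa_{2k}\leq(1-\frac1{2C})\kappa_k$. As $\kappa_k$ decreases with $k$, it follows that $\kappa_k\leq Ck^{-\alpha}$ for some $\alpha>0$.

\medskip
\noindent\emph{The gradient term.} Put
$$
U_k'=(k-\Delta)^{-1}|\nabla h|^2=(1-\Delta_g)^{-1}|\nabla h|_g^2,\qquad\kappa'_k=\sup U'_k,
$$
and write $\mathcal E'=(U'_k-U'_{2k})(x)$ and $\mu_y=\mu_y^1$. For any $f$ we have $\int f\,d\mu_y-f(y)=(1-\Delta_g)^{-1}\Delta_gf(y)$. Taking $f=h$ and then $f=(h-h(y))^2$ gives
\begin{equation}\label{moments}
\left|\int(h-h(y))\,d\mu_y\right|\leq\kappa_k,\qquad\left|\int(h-h(y))^2d\mu_y-2U'_k(y)\right|\leq4\kappa_k .
\end{equation}
In particular $\kappa'_k\leq C$.

Let $0<\eta\leq1/2$. By Lemmas \ref{oscillation} and \ref{harnack} there are a constant $c\in[-1,1]$ and a set $A$ such that $(h-c)^2\leq C_\eta\mathcal E'$ on $A$ and $\mu_y(A)\geq1-\eta$ for all $y\in\mathcal B$. For such $y$, we use \eqref{moments} and Cauchy--Schwarz on the complement of $A$ to get
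$$
\tfrac12|h(y)-c|\leq(C_\eta\mathcal E')^{1/2}+\left|\int_A(h-h(y))\,d\mu_y\right|
\leq(C_\eta\mathcal E')^{1/2}+\kappa_k+\eta^{1/2}(2\kappa'_k+4\kappa_k)^{1/2}.
$$
For a fixed small $\eta$ we conclude that
$$
m:=\sup_{\mathcal B}\,(h-c)^2\leq C\mathcal E'+\tfrac12\kappa'_k+C\kappa_k .
$$
The function $W=U'_k+\frac12\big((h-c)^2-m\big)-2U_k$ has $\Delta_gW\geq W$ and $W\leq\kappa'_k$ on $\mathcal B$. So Proposition \ref{barrier} gives
$$
U'_k(x)\leq C\mathcal E'+\tfrac12\kappa'_k+C\kappa_k .
$$
As before, $\kappa'_{2k}\leq(1-\frac1{2C})\kappa'_k+\kappa_k$. Hence $\kappa'_k\leq Ck^{-\alpha}$, after decreasing $\alpha$.

This proves that $U=(k-\Delta)^{-1}q\leq Ck^{-\alpha}$. Finally, integration by parts and Cauchy--Schwarz give
$$
\int\frac qUf^2\,\omega_u^n=\int\left(k-\frac{\Delta U}U\right)f^2\,\omega_u^n\leq\int\left(kf^2+|\nabla f|^2\right)\omega_u^n ,
$$
which implies \eqref{form}. \qed

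\section{Higher order estimates}\label{higher}

\begin{proposition}\label{smoothing}
Let $u$ solve \eqref{flow} on $[0,T]$ with $F\leq K$, and let $t_0>0$. Then for $t\in[t_0,T]$ and every $r$,
$$
\omega_u\geq C^{-1}\omega,\qquad\|u\|_{C^r}\leq C_r .
$$
The constants depend only on $(X,\omega)$, $a$, $K$, $t_0$ and $r$.
\end{proposition}

\begin{proof}
Each step below discards a short initial interval, whose length is a fixed fraction of $t_0$.

\emph{Bounds on $F$ and $P$.} Since $\Ent(u)\leq K$, Lemma \ref{sublinear} bounds $u$, and Lemma \ref{median} bounds $P$ when $a=0$. When $a>0$, \eqref{system} gives $\Delta(P+u)\leq a\dot u+C$ and $\Delta(P-u)\geq a\dot u-C$. By the maximum principle, at each time
\begin{equation}\label{P bound}
-\sup F-C\leq P\leq-\inf F+C .
\end{equation}
So $P\geq-C$ in both cases. Using $\tr_u\omega\geq ne^{-F/n}$, we find
$$
(\partial_t-\Delta)(F+2u)\geq\tr_u\omega+(a+2)(F+P)-C\geq\tfrac12e^{-F/n}-C .
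$$
The minimum $l(t)$ of $F+2u$ therefore satisfies $l'\geq C^{-1}e^{-l/n}-C$ almost everywhere. This bounds $F$ from below at positive times, independently of $l(0)$. By \eqref{P bound}, $P$ is then bounded too. As $\tr_u\omega\geq1/C$, we also have $|\Delta P|\leq C\tr_u\omega$. So Theorem \ref{kato} applies at each time with $h=P$.

\emph{The Laplacian bound.} We use the integral method of Chen--He \cite{chen-he-ma} and Chen--Cheng \cite{chen-cheng}; compare also \cite{cheng-tian}. Put $\tau=\tr_\omega\omega_u$ and $Z=\log\tau+F^2$. The Aubin--Yau inequality $\Delta\log\tau\geq\tau^{-1}\Delta_\omega F-C\tr_u\omega$ and \eqref{system} give
$$
(\partial_t-\Delta)Z\leq\tau^{-1}\Delta_\omega P+C\tr_u\omega-2|\nabla F|^2 .
$$
For the rest of this step, integrals are taken against $\omega_u^n$. For $p\geq1$,
\begin{multline*}
\frac d{dt}\int e^{pZ}=\int e^{pZ}(p\dot Z+\dot F)\\
\leq\int e^{pZ}\left(-p^2|\nabla Z|^2-p\langle\nabla Z,\nabla F\rangle-2p|\nabla F|^2+Cp\tr_u\omega+p\tau^{-1}\Delta_\omega P\right).
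\end{multline*}
In the last term we write $e^{pZ}\tau^{-1}\omega_u^n=e^{(p-1)Z+F^2+F}\omega^n$ and integrate by parts with respect to $\omega$. Since $|\nabla f|_\omega^2\leq\tau|\nabla f|^2$ for every $f$, that term is at most
$$
p\int e^{pZ}\left(p|\nabla Z|+C|\nabla F|\right)|\nabla P| .
$$
By Cauchy--Schwarz, with $f=e^{pZ/2}$,
$$
\frac d{dt}\int f^2+2\int|\nabla f|^2\leq Cp^2\int\left(\tr_u\omega+|\nabla P|^2\right)f^2 .
$$
Add $\int f^2\tr_u\omega$ to both sides and apply \eqref{form}, with $k$ a large multiple of $p^{2/\alpha}$. We get
\begin{equation}\label{moser}
\frac d{dt}\int f^2+\int|\nabla f|^2+\int f^2\tr_u\omega\leq Cp^{2/\alpha}\int f^2 .
\end{equation}

Since $F$ is bounded, $e^{Z/n}\leq C\tr_u\omega$. By \eqref{moser} and H\"older's inequality, $y=\int e^{pZ}$ satisfies $y'\leq C_py-C^{-1}y^{1+1/(np)}$. This bounds $y$ at positive times, independently of its initial value. So $\tau$ is bounded in every $L^p$.

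Now choose $b<2$ so close to $2$ that $W^{1,b}(X,\omega)$ embeds in $L^s$ for some $s>2$. The bounds on $\tau$ and H\"older's inequality give a uniform Sobolev inequality $\|f\|_{L^s}^2\leq C\int(|\nabla f|^2+f^2)$. The constant in \eqref{moser} grows polynomially in $p$, so parabolic Moser iteration bounds $Z$ from above. Hence $C^{-1}\omega\leq\omega_u\leq C\omega$.

\emph{Higher derivatives.} By \eqref{system}, $F$ now solves a uniformly parabolic equation with bounded right-hand side. The Krylov--Safonov theorem makes $F$ H\"older continuous. For the complex Monge--Amp\`ere equation, a Laplacian bound and a H\"older bound on the positive density imply a $C^{2,\gamma}$-bound \cite{wang}. Since $\dot u$ is bounded, interpolation shows that $\omega_u$ is also H\"older continuous in time. We can therefore apply the parabolic Schauder estimates to
\begin{equation}\label{bootstrap}
(\partial_t-\Delta)(F-au)=\bar S+an-\tr_u(\chi+a\omega).
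\end{equation}
They bound $F$ in $C^{2,\gamma'}$ for some $\gamma'>0$, and differentiating the Monge--Amp\`ere equation then bounds $u$ in $C^{4,\gamma'}$. Each repetition of this argument gains two more derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Short-time existence for $a=0$ is due to Chen--Zheng \cite{chen-zheng}. Here is an argument for all $a\geq0$. Let $h^{r,\gamma}$ denote the closure of $C^\infty(X)$ in $C^{r,\gamma}$. The equations
$$
(\Delta-a)P=aF+\bar S-\tr_u\chi,\qquad\int(F+P)\,\omega_u^n=0
$$
define a smooth map $u\mapsto P(u)$ from the K\"ahler potentials in $h^{r+2,\gamma}$ to $h^{r+2,\gamma}$. Write $u=u_0+w$, and let $\Delta_0$ be the Laplacian of the initial metric. The flow is
$$
\dot w-\Delta_0w=\big[F(u_0+w)-F(u_0)-\Delta_0w\big]+F(u_0)+P(u_0+w),\qquad w(0)=0 .
$$
The solution operator of the heat equation maps $C([0,T];h^{r,\gamma})$ to $C([0,T];h^{r+2,\gamma})$, with norm bounded for $T\leq1$ \cite{angenent}. The term in square brackets is quadratically small in $w$. The other two terms take values in $h^{r+2,\gamma}$, so by Duhamel's formula their contribution has size and Lipschitz constant $O(T)$. The contraction principle gives a unique short-time solution for each $r$. Bootstrapping with \eqref{bootstrap} shows that it is smooth.

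Suppose that the maximal time of existence $T$ is finite. By Lemma \ref{entropy} the entropy is bounded on $[0,T)$. Proposition \ref{upper}, with $K$ sufficiently large, then bounds $F$ from above. By Proposition \ref{smoothing}, $\omega_u$ converges smoothly to a K\"ahler metric as $t\to T$. The flow can be restarted there, which is a contradiction.
\end{proof}

\section{Completing the proof of Theorem \ref{convergence}}\label{completing}

Two more lemmas are needed to deal with automorphisms.

\begin{lemma}\label{gauge}
For every $\sigma\in G$ we have $|\log(\sigma^*\omega^n/\omega^n)|\leq C(1+I(\omega,\sigma^*\omega))$.
\end{lemma}

\begin{proof}
Write $\sigma^*\omega=\omega_\phi$. The metrics $\omega$ and $\omega_\phi$ are isometric, so their Green's functions have the same lower bound. Hence $\sup\phi\leq V^{-1}\int\phi\,\omega^n+C$ and $\inf\phi\geq V^{-1}\int\phi\,\omega_\phi^n-C$, which gives $\osc\phi\leq I(\omega,\omega_\phi)+C$. The Chern--Lu inequality $\Delta_\omega\log\tr_\omega\omega_\phi\geq-1-B\tr_\omega\omega_\phi$ holds with $B$ independent of $\sigma$. The maximum principle applied to $\log\tr_\omega\omega_\phi+(B+1)\phi$ gives $\log\tr_\omega\omega_\phi\leq C(1+\osc\phi)$. This proves the upper bound, and the lower bound follows on replacing $\sigma$ by $\sigma^{-1}$.
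\end{proof}

\begin{lemma}\label{lojasiewicz}
Every cscK metric $\omega_*\in[\omega]$ has a $C^\infty$-neighbourhood on which $\M-\M(\omega_*)\leq C\|\dot u\|_a^2$, where $\dot u$ is defined by \eqref{flow}.
\end{lemma}

\begin{proof}
Both sides are $G$-invariant. Write the metric as $\omega_*+\dd\phi$, with $\phi$ small. Let $\mathcal D=\bar\partial\nabla^{1,0}$, and let $\mathcal N$ be its kernel on real functions at $\omega_*$. The gradient of $f\in\mathcal N$ generates automorphisms, which change the potential by a fixed non-zero multiple of $f$ to first order. So, by the implicit function theorem, we may apply an automorphism and add a constant to make $\phi$ orthogonal to $\mathcal N$, while keeping it small.

Let $m(s)$ be the K-energy of $\omega_s=\omega_*+s\,\dd\phi$. Then $m'(0)=0$. The second variation formula \cite{szekelyhidi-book} gives, for $0\leq s\leq1$,
$$
m''(s)=\frac1V\int\left(|\mathcal D\phi|^2+(S-\bar S)|\nabla\phi|^2\right)\omega_s^n\geq c\|\phi\|_{L^2_2}^2 ,
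$$
where the integrand is computed using $\omega_s$. The inequality holds at $s=0$ by ellipticity, and persists because $\phi$ is small. Hence $m(1)-m(0)$ and $c\|\phi\|_{L^2_2}^2$ are both at most $m'(1)$. By \eqref{flow}, $m'(1)\leq\|\phi\|_a\|\dot u\|_a\leq C\|\phi\|_{L^2_2}\|\dot u\|_a$. The lemma follows.
\end{proof}

We can now prove Theorem \ref{convergence}. By \cite{bdl} we may assume that $\M$ is proper modulo $G$. Then $\M$ is $G$-invariant, since it is bounded below and affine along orbits of one-parameter subgroups. Write $\omega(t)$ for the flow and $\M_\infty$ for the limit of $\M(t)$, and put $\vartheta(t)=\M(t)-\M_\infty$. By properness there are $\sigma_t\in G$ with $I(\omega,\sigma_t^*\omega(t))\leq C$. As in \cite{tian-zheng}, we first work modulo these automorphisms.

\medskip
\noindent\emph{Uniform estimates modulo $G$.} Consider the flow $s\mapsto\sigma_t^*\omega(t+s)$ for $s\in[0,K]$. By Lemma \ref{entropy}, both $I$ and the entropy are at most $C(1+K\vartheta(t))$ along it, with $C$ independent of $t$ and $K$. The functional $I$ is symmetric and $G$-invariant, and satisfies the triangle inequality up to a constant factor \cite[Theorem 1.8]{bbegz}. Hence $\sigma=\sigma_t^{-1}\sigma_{t+K}$ has $I(\omega,\sigma^*\omega)\leq C(1+K\vartheta(t))$.

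Choose first $t_0$ and then $K$ sufficiently large. Then $\sigma_{t_0}^*\omega(t_0)$ has $F\leq K$. Moreover, for all $t\geq t_0$ the entropy above is at most $\delta K$, with $\delta$ as in Proposition \ref{upper}, and Lemma \ref{gauge} gives
\begin{equation}\label{change}
|\log(\sigma^*\omega^n/\omega^n)|\leq K/2 .
\end{equation}
Put $t_j=t_0+jK$ and suppose that $\sigma_{t_j}^*\omega(t_j)$ has $F\leq K$. By Proposition \ref{upper}, $\sigma_{t_j}^*\omega(t)$ has $F\leq\frac43K$ on $[t_j,t_{j+1}]$, and $F\leq K/3$ at $t_{j+1}$. By \eqref{change}, $\sigma_{t_{j+1}}^*\omega(t_{j+1})$ again has $F\leq K$. So these bounds hold for all $j$. Using \eqref{change} once more, we see that $\sigma_{t_j}^*\omega(t)$ has $F\leq2K$ on $[t_{j-1},t_{j+1}]$. By Proposition \ref{smoothing}, the metrics
$$
\tilde\omega(t)=\sigma_{t_j}^*\omega(t),\qquad t\in[t_j,t_{j+1}),\quad j\geq1,
$$
lie in a set of K\"ahler metrics which is compact in $C^\infty$.

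\medskip
\noindent\emph{Convergence.} The function $\|\dot u\|_a^2$ is integrable in $t$ by \eqref{dissipation}. It is $G$-invariant, so its derivative is bounded by the estimates just proved. It therefore tends to zero. Thus every limit point of $\tilde\omega(t)$ as $t\to\infty$ is a cscK metric with K-energy $\M_\infty$. By compactness and Lemma \ref{lojasiewicz}, $\vartheta\leq-C\vartheta'$ for large $t$. So $\vartheta$ decays exponentially. By \eqref{dissipation} and Cauchy--Schwarz on unit intervals,
\begin{equation}\label{length}
\int_t^\infty\|\dot u\|_a\,ds\leq Ce^{-ct}.
\end{equation}

We now return to the original flow. The inequality $\dot D\leq C\sqrt{1+D}\,\|\dot u\|_a$ from the proof of Lemma \ref{entropy} shows that $I$ and the entropy are bounded for all time. The first step therefore applies with every $\sigma_t$ equal to the identity, and $\omega(t)$ itself stays in a compact set. Since $\dot u$ has mean zero, \eqref{length} and the Poincar\'e inequality show that $u(t)$ converges exponentially in $L^2$. By interpolation it converges exponentially in every $C^r$, and the limit is cscK. \qed

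\section{Recovering Calabi flow}\label{calabi limit}

It remains to prove Theorem \ref{limit}. Write $u=u^\varepsilon$ and $z=\dot u=(1-\varepsilon\Delta)^{-1}(S-\bar S)$. Fix $c>0$ so small that $\|u-u^0\|_{C^8}\leq c$ implies $\omega_u\geq\frac12\omega_{u^0}$. Let $[0,T']$ be the largest subinterval of $[0,T]$ on which $\|u-u^0\|_{C^8}\leq c$. We work on this interval, with constants independent of $\varepsilon$ and $T'$.

The operator $(1-\varepsilon\Delta)^{-1}$ commutes with $\Delta$ and is a contraction on $L^2$ and on $L^\infty$. In particular $\Delta^2z$ is bounded, and so $z$ is bounded in $C^2$. Let $\|\cdot\|$ be the norm of $L^2(\omega_u^n)$, and for $r\geq1$ put $N_r=1+\|\Delta^rS\|$. The expression $\Delta^rS$ is a quasilinear elliptic operator of order $2r+4$ in $u$. Elliptic estimates and the Gagliardo--Nirenberg--Moser product inequalities give
$$
\|u\|_{L^2_{2r+4}}+\|S\|_{L^2_{2r}}+\|z\|_{L^2_{2r}}\leq CN_r,\qquad\|z\|_{L^2_{2r+2}}\leq C\left(N_r+\|\Delta^{r+1}z\|\right).
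$$
We have $\partial_tS=-\Delta^2z-\langle\Ric(\omega_u),\dd z\rangle$ and $(\partial_t\Delta)f=-\langle\dd z,\dd f\rangle$. The same product inequalities show that
$$
\partial_t(\Delta^rS)=-\Delta^{r+2}z+\mathcal R,\qquad\|\mathcal R\|\leq C\left(N_r+\|\Delta^{r+1}z\|\right).
$$
Since $S-\bar S=(1-\varepsilon\Delta)z$,
$$
\int\Delta^rS\;\Delta^{r+2}z\;\omega_u^n=\|\Delta^{r+1}z\|^2+\varepsilon\|\nabla\Delta^{r+1}z\|^2\geq\|\Delta^{r+1}z\|^2 .
$$
It follows that $\frac d{dt}\|\Delta^rS\|^2\leq CN_r^2$. So $u$ and $z$ are bounded in every $C^r$ on $[0,T']$, uniformly in $\varepsilon$.

The difference $w=u-u^0$ vanishes at $t=0$ and satisfies
$$
\dot w=S(\omega_u)-S(\omega_{u^0})+\varepsilon\Delta z=-\mathcal Aw+\varepsilon\Delta z .
$$
Here $-\mathcal A$ is the average of the linearised scalar curvature operators along the segment from $u^0$ to $u$. The operator $\mathcal A$ is uniformly strongly elliptic of order four, and its coefficients are bounded in every $C^r$. By the inequalities of G\aa rding and Gronwall, every Sobolev norm of $w$ is $O(\varepsilon)$ on $[0,T']$. For small $\varepsilon$ this gives $\|w\|_{C^8}<c$, so $T'=T$ and the theorem is proved. \qed

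\begin{thebibliography}{99}
\small

\bibitem{angenent} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{bgl} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{berman} R. Berman, From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit, \emph{Math. Z.} 291 (2019).

\bibitem{bbegz} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, \emph{J. Reine Angew. Math.} 751 (2019).

\bibitem{bdl} R. Berman, T. Darvas and C. H. Lu, Regularity of weak minimizers of the K-energy and applications to properness and K-stability, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem{caffarelli-gutierrez} L. Caffarelli and C. Guti\'errez, Properties of the solutions of the linearized Monge--Amp\`ere equation, \emph{Amer. J. Math.} 119 (1997).

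\bibitem{calabi} E. Calabi, Extremal K\"ahler metrics, in \emph{Seminar on Differential Geometry}, Princeton University Press, 1982.

\bibitem{chen-cheng} X. X. Chen and J. Cheng, On the constant scalar curvature K\"ahler metrics (I), (II), \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem{chen-cheng-parabolic} X. X. Chen and J. Cheng, The $L^\infty$ estimates for parabolic complex Monge--Amp\`ere and Hessian equations, arXiv:2201.13339.

\bibitem{chen-he-flow} X. X. Chen and W. He, On the Calabi flow, \emph{Amer. J. Math.} 130 (2008).

\bibitem{chen-he-ma} X. X. Chen and W. He, The complex Monge--Amp\`ere equation on compact K\"ahler manifolds, \emph{Math. Ann.} 354 (2012).

\bibitem{chen-zheng} X. X. Chen and K. Zheng, The pseudo-Calabi flow, \emph{J. Reine Angew. Math.} 674 (2013).

\bibitem{cheng-tian} J. Cheng and J. Tian, An improvement of regularity result for pseudo Calabi flow, arXiv:2603.19405.

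\bibitem{chrusciel} P. Chru\'sciel, Semi-global existence and convergence of solutions of the Robinson--Trautman (2-dimensional Calabi) equation, \emph{Comm. Math. Phys.} 137 (1991).

\bibitem{darvas-zhang} T. Darvas and K. Zhang, Understanding entropy using Aubin--Yau deformations, arXiv:2610.21198.

\bibitem{donaldson-sun} S. K. Donaldson and S. Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, \emph{Acta Math.} 213 (2014).

\bibitem{fine} J. Fine, Calabi flow and projective embeddings, with an appendix by K. Liu and X. Ma, \emph{J. Differential Geom.} 84 (2010).

\bibitem{guedj-to} V. Guedj and T. D. T\^o, K\"ahler families of Green's functions, \emph{J. \'Ec. polytech. Math.} 12 (2025).

\bibitem{gps} B. Guo, D. H. Phong and J. Sturm, Green's functions and complex Monge--Amp\`ere equations, \emph{J. Differential Geom.} 127 (2024).

\bibitem{kolodziej} S. Ko\l odziej, The complex Monge--Amp\`ere equation, \emph{Acta Math.} 180 (1998).

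\bibitem{lwz-surfaces} H. Li, B. Wang and K. Zheng, Long-time existence of the Calabi flow on K\"ahler surfaces with bounded Sobolev constants, arXiv:2610.05217.

\bibitem{lwz-schauder} H. Li, B. Wang and K. Zheng, Global $C^{2,\alpha}$ estimate for complex Monge--Amp\`ere equations on compact K\"ahler manifolds, arXiv:2610.14870.

\bibitem{li-book} P. Li, \emph{Geometric analysis}, Cambridge University Press, 2012.

\bibitem{liu-szekelyhidi} G. Liu and G. Sz\'ekelyhidi, Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{openai} OpenAI, A finite-time singularity of Calabi flow on projective space, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{saloff-coste} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.

\bibitem{simanca} S. Simanca, Heat flows for extremal K\"ahler metrics, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 4 (2005).

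\bibitem{streets} J. Streets, Long time existence of minimizing movement solutions of Calabi flow, \emph{Adv. Math.} 259 (2014).

\bibitem{szekelyhidi-book} G. Sz\'ekelyhidi, \emph{An introduction to extremal K\"ahler metrics}, American Mathematical Society, 2014.

\bibitem{tian-book} G. Tian, \emph{Canonical metrics in K\"ahler geometry}, Birkh\"auser, 2000.

\bibitem{tian-zheng} J. Tian and K. Zheng, Pseudo-Calabi flow on toric variety, arXiv:2610.34340.

\bibitem{wang} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations, \emph{Math. Res. Lett.} 19 (2012).

\bibitem{yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, \emph{Comm. Pure Appl. Math.} 31 (1978).

\end{thebibliography}

\end{document}
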